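\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\MST}{MST}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\polylog}{polylog}

\title{Tight lightness bounds for spanners of minor-free graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the worst-case lightness of $(1+\eps)$-spanners of $K_h$-minor-free graphs, up to an absolute constant factor, for every $h$ and every $0<\eps<1$. For $h\ge 6$ it is
\[
\Theta\left(\frac{\log\min\{h,2/\eps\}}{\eps^2}+\frac{h\sqrt{\log h}}{\eps}\left(1+\frac{\log(1/\eps)}{\log\log h}\right)\right),
\]
and for $h\in\{4,5\}$ it is $\Theta(1/\eps)$. The greedy spanner attains these bounds. This improves the theorem of Borradaile, Le and Wulff-Nilsen~\cite{BLW17}, as well as both the upper and the lower bound of Le and Solomon~\cite{LS23}. Those upper bounds use the excluded minor only through the sparsity of minors. Our saving of $\log\log h$ comes from a further property: a graph that is almost extremally dense at too many nearby scales has a large clique minor.
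\end{abstract}

\section{Introduction}

Spanners, introduced by Peleg and Sch\"affer~\cite{PS89}, give up a little accuracy in distances in exchange for a smaller graph. A spanning subgraph $S$ of an edge-weighted graph $G$ is a \emph{$(1+\eps)$-spanner} if $d_S(x,y)\le(1+\eps)d_G(x,y)$ for every pair of vertices.\footnote{Notation, and the results on graph minors that we quote, are collected in Appendix~\ref{app:notation}. Logarithms are to base $2$, and hidden constants are absolute unless a subscript says otherwise.} Its \emph{lightness} is $w(S)/w(\MST(G))$. Throughout, $0<\eps<1$.

Greedy spanners have lightness $O(1/\eps)$ in planar graphs~\cite{ADDJS93}, and the same order of lightness is achievable in any fixed genus~\cite{Grigni00}. Let $\sigma=h\sqrt{\log h}$, which is the order of the largest density of a $K_h$-minor-free graph. For these graphs, Grigni and Sissokho~\cite{GS02} obtained lightness $O(\sigma\eps^{-1}\log n)$. Borradaile, Le and Wulff-Nilsen~\cite{BLW17} gave the first bound independent of the number $n$ of vertices, namely
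\begin{equation}\label{eq:BLW}
O\left(\frac{\sigma}{\eps^3}\log\frac1\eps\right).
\end{equation}
The best bounds that we know of are due to Le and Solomon~\cite{LS23}. For $h\ge6$, they place the worst-case lightness between
\begin{equation}\label{eq:LS}
\Omega\left(\frac h\eps+\frac1{\eps^2}\right)\qquad\text{and}\qquad O\left(\left(\frac\sigma\eps+\frac1{\eps^2}\right)\polylog\frac1\eps\right).
\end{equation}
We close this gap. Neither side of~\eqref{eq:LS} turns out to be the answer. Define
\[
\Lambda_1=\frac{\log\min\{h,2/\eps\}}{\eps^2},\qquad
\Lambda_2=\frac{\sigma}{\eps}\left(1+\frac{\log(1/\eps)}{\log\log h}\right).
\]

\begin{theorem}\label{thm:main}
Let $h\ge6$ and $0<\eps<1$. The greedy $(1+\eps)$-spanner of every $K_h$-minor-free graph has lightness $O(\Lambda_1+\Lambda_2)$. There is a $K_h$-minor-free graph all of whose $(1+\eps)$-spanners have lightness $\Omega(\Lambda_1+\Lambda_2)$.
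\end{theorem}

The upper bound applies to $H$-minor-free graphs with $h=\max\{6,|V(H)|\}$. For a fixed excluded minor it is $O_H(1/\eps^2)$, with no logarithmic factor. When $h$ grows, logarithmic factors are unavoidable. For example, at $\eps=h^{-1/2}$ the optimum is $\Theta(\frac\sigma\eps\cdot\frac{\log h}{\log\log h})$.

Connected $K_3$-minor-free graphs are trees, so only two values of $h$ remain. They behave like planar graphs.

\begin{theorem}\label{thm:five}
The greedy $(1+\eps)$-spanner of every $K_5$-minor-free graph has lightness at most $1+40/\eps$. There is a $K_4$-minor-free graph all of whose $(1+\eps)$-spanners have lightness at least $1/(3\eps)$.
\end{theorem}

\subsection{Implication: Approximating TSP}

Demaine, Hajiaghayi and Kawarabayashi~\cite{DHK11} approximate the traveling salesperson problem in $H$-minor-free graphs by first passing to a spanner. As used in~\cite{BLW17}, their scheme turns lightness $L$ into running time $2^{O_H(L/\eps)}n^{O(1)}$. With Theorem~\ref{thm:main}, this becomes $2^{O_H(1/\eps^3)}n^{O(1)}$. With Theorem~\ref{thm:five}, it becomes $2^{O(1/\eps^2)}n^{O(1)}$ for $K_5$-minor-free graphs.

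\subsection{Techniques}

The analyses in~\cite{BLW17,LS23}, which build on Chechik and Wulff-Nilsen~\cite{CW16}, maintain a hierarchy of clusters whose scales are a factor $1/\eps$ apart. A potential, initially of the order of $w(\MST)$, pays for the edges. About $\log(1/\eps)$ hierarchies are needed to cover all edge weights, and each one spends the whole potential. We keep two ideas from this work: a potential that decreases with the scale, and the fact that the spanner edges of one scale form a simple minor on small clusters. However, we treat $\log(1/\eps)$ consecutive scales together, on a single tree.

Some edges are short cuts along a path of this tree. We charge them to a version of the \emph{truncated variation} of the path, a functional from real analysis (see {\L}ochowski~\cite{Loch12}). This gives $\Lambda_1$.

The other edges have their ends on a light forest, and sparsity bounds their contribution by $O(\sigma/\eps)$ per scale. We show that $\Theta(\log\log h)$ consecutive scales together contribute no more than that. Here we use the method of Thomason~\cite{Thomason01}, of Norin, Postle and Song~\cite{NPS23} and of Norin and Postle~\cite{NP23}, who build a clique minor by linking many small dense subgraphs.

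Our lower bound for $\Lambda_1$ places a gadget with many scales inside the recursion of Le and Solomon~\cite{LS23}. For $\Lambda_2$ we stack random bipartite graphs at scales a factor $\log h$ apart. Theorem~\ref{thm:five} is proved by a charging scheme in the tradition of~\cite{ADDJS93,Grigni00,GH12}.

\subsection{Future directions}

Our bounds are tight when the excluded minor is a clique. For a particular non-complete $H$ they need not be, and it would be interesting to know which $H$ allow lightness $O_H(1/\eps)$. For stretch $(2k-1)(1+\eps)$, Bodwin, Hoppenworth and Tan~\cite{BHT25} found the dependence on $h$ up to polylogarithmic factors, assuming the girth conjecture. We do not address the joint dependence on $h$ and $\eps$ in that range.

\section{Bounding the lightness of the greedy spanner}\label{sec:bound}

Let $S$ be the greedy spanner of a $K_h$-minor-free graph, where $h\ge6$, and let $M\subseteq S$ be a minimum spanning tree. By the reduction in Appendix~\ref{app:greedy}, we may assume the following. The parameter $\eps$ is a power of two and $\eps\le2^{-10}$. Edges of $M$ have weight at most $\eps^2$, and all other edges have weight at least $1$. Finally, for every edge $e$ of $S$,
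\begin{equation}\label{eq:greedy}
\text{every walk in $S-e$ between the ends of $e$ is longer than $(1+\eps)w(e)$.}
\end{equation}
We write $d$ for $d_S$. By~\eqref{eq:greedy}, $d(u,v)=w(uv)$ for every edge $uv$.

For $i\ge0$, let $\ell_i=2^i$ and $r_i=\eps\ell_i/100$. \emph{Level $i$} is the set $E_i$ of edges with weight in $[\ell_i,2\ell_i)$. For $j\ge0$, \emph{window $j$} is the set $W_j$ of edges with weight in $[\eps^{-j},\eps^{-j-1})$. Each window is a union of $\log(1/\eps)$ levels.

A \emph{$\rho$-skeleton} is a connected subgraph of $S$, possibly a single vertex, that has no edge heavier than $\rho$ and is within distance $\rho$ of every vertex of $S$. Let $\Psi(\rho)$ be the least weight of a $\rho$-skeleton, and let $\rho_j=\eps^{2-j}$. The function $\Psi$ is non-negative and non-increasing, and $\Psi(\rho_0)\le w(M)$. We will prove:

\begin{lemma}\label{lem:window}
For every $j\ge0$, $\ w(W_j)=O(\Lambda_1+\Lambda_2)\cdot\big(\Psi(\rho_j)-\Psi(\rho_{j+4})\big)$.
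\end{lemma}

The differences on the right sum to at most $4w(M)$. Hence
\[
w(S)=w(M)+\sum_{j\ge0}w(W_j)=O(\Lambda_1+\Lambda_2)\,w(M),
\]
which is the upper bound of Theorem~\ref{thm:main}.

\subsection{Proof overview}

Fix $j$, and put
\[
W=W_j,\qquad \rho=\rho_j,\qquad D=\eps^{-j-1},\qquad \Delta=\Psi(\rho_j)-\Psi(\rho_{j+4}).
\]
Edges of $W$ are lighter than $D$, and $\rho_{j+4}>1000D$. We only consider levels $i$ inside $W$, and for these $\rho\le r_i/10$.

Let $T$ be a lightest $\rho$-skeleton; it is a tree. We move the ends of the edges of $W$ onto $T$. If we modify $T$ at scale $O(D)$ and keep it connected, we obtain a $\rho_{j+4}$-skeleton. So no such modification saves more than $\Delta$.

In Phase 1 we use this fact to replace $T$ by a union of few paths, and we classify each edge of $W$ as \emph{straight} or \emph{winding}. In Phase 2 we show that the straight edges weigh $O(\Lambda_1\Delta)$. In Phase 3 we place the ends of all winding edges on a forest of weight $O(\Delta)$. In Phase 4 we show that the edges on any forest weigh $O(\Lambda_2)$ times as much as the forest. That phase needs a lemma on unweighted graphs, which is proved in Section~\ref{sec:dense}. The lower bound of Theorem~\ref{thm:main} is in Section~\ref{sec:lower}, and Theorem~\ref{thm:five} is in Section~\ref{sec:five}.

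\section{Paying for one window}\label{sec:window}

Map each vertex $v$ of $S$ to a nearest vertex $\pi(v)$ of $T$, breaking ties by a fixed order. The \emph{feet} of an edge $e=uv\in W$ are $x=\pi(u)$ and $y=\pi(v)$. They satisfy $|d(x,y)-w(e)|\le2\rho$. Let $T^+$ be obtained from $T$ by joining the two feet of each edge of $W$. The fibers of $\pi$ are connected in $S$, so $T^+$ is a minor of $S$.

\begin{observation}\label{obs:feet}
Let $e\in E_i$ have feet $x,y$.
\begin{enumerate}[(a)]
\item If another edge $e'\in E_i$ has feet $x',y'$, in either order, then
\[d(x,x')+d(y,y')\ge|w(e)-w(e')|+99r_i.\]
\item Every $x$-to-$y$ walk in $T$ has an interior vertex $z$ with $d(x,z)+d(z,y)\ge w(e)+99r_i$.
\end{enumerate}
\end{observation}
\begin{proof}
Let $e=uv$ and $e'=u'v'$, named to match the feet. For (a), assume $w(e)\ge w(e')$. Take a shortest $u$-to-$u'$ path, then $e'$, then a shortest $v'$-to-$v$ path. If this walk avoids $e$, then~\eqref{eq:greedy} gives $d(u,u')+d(v,v')\ge w(e)-w(e')+\eps\ell_i$. If it uses $e$, the same inequality holds because its left side is at least $w(e)$. Passing to the feet loses at most $4\rho<r_i$.

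For (b), let $z$ be the first vertex of the walk with $d(x,z)\ge w(e)/2$. Then $w(e)/2-\rho\le d(u,z)\le w(e)/2+2\rho$, so a shortest $u$-to-$z$ path avoids $e$. If a shortest $z$-to-$v$ path also avoids $e$, then $d(u,z)+d(z,v)\ge(1+\eps)w(e)$ by~\eqref{eq:greedy}. Otherwise $d(z,v)\ge w(e)$, and the same bound holds. Passing to the feet loses at most $2\rho$. The inequality forces $z\notin\{x,y\}$.
\end{proof}

Let $Z$ be a subforest of $T$. In each component of $Z$ of weight at least $r_i$, choose a maximal set of centers at pairwise tree distance more than $2r_i$. Assign each vertex of the component to its nearest center in the tree, breaking ties by a fixed order. The resulting vertex-disjoint subtrees are the \emph{$i$-clusters} of $Z$. We say that $Z$ \emph{supports} a set $F\subseteq W$ if, for every $i$, all feet of edges of $F\cap E_i$ lie in components of $Z$ of weight at least $r_i$. In that case, the \emph{cluster graph} $\mathcal K_i$ has the $i$-clusters as vertices and $F\cap E_i$ as edges. The next observation is our version of~\cite[Observation~3]{BLW17}.

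\begin{observation}\label{obs:clusters}
Every $i$-cluster has weight at least $r_i/2$. The graph $\mathcal K_i$ is simple and $K_h$-minor-free, and it has at most $2w(Z)/r_i$ vertices.
\end{observation}
\begin{proof}
A cluster contains every vertex of its component within tree distance $r_i$ of its center. So it is the whole component, or it contains a path of length at least $r_i-\rho$. Clusters have diameter at most $4r_i$. This excludes loops, and Observation~\ref{obs:feet}(a) excludes parallel edges. Finally, $\mathcal K_i$ is a minor of $T^+$.
\end{proof}

\subsection{Phase 1: Unrolling the skeleton}

Let $T^\circ$ be a minimal subtree of $T$ that is within tree distance $D$ of every vertex of $T$. It is a $\rho_{j+4}$-skeleton, so
\begin{equation}\label{eq:core}
w(T)-w(T^\circ)\le\Delta.
\end{equation}
Until the end of Phase 3 we assume that $T^\circ$ has an edge. The other case is treated at the end of the section.

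By minimality, the part of $T$ hanging from any leaf of $T^\circ$ contains a path of length at least $D-\rho\ge D/2$. So $T^\circ$ has at most $2\Delta/D$ leaves. Cutting it at its vertices of degree at least three gives at most $4\Delta/D$ paths. Assign each vertex of $T^\circ$ to one of these paths that contains it. Walk along each path from end to end, and at each assigned vertex make a depth-first tour of the part of $T$ hanging there. We regard this walk as an abstract weighted path, called a \emph{strand}.

Glue the strands at their ends, in the way the paths are glued in $T^\circ$. The result is a tree $\Gamma$ with a natural map $\gamma$ onto $T$. Each edge of $T$ has at most two preimages, and $w(\Gamma)\le w(T)+\Delta$ by~\eqref{eq:core}. For $p,q\in V(\Gamma)$ we abbreviate $d(\gamma(p),\gamma(q))$ to $d(p,q)$. Note that $d(p,q)\le d_\Gamma(p,q)$. A \emph{link} is a new edge $pq$ of weight $d(p,q)$.

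\begin{claim}\label{clm:surgery}
Take edge-disjoint subpaths of strands, each of length at most $10D$, and delete their edges and interior vertices from $\Gamma$. Add links of weight at most $10D$ between remaining vertices. If the result is connected, then the deleted weight exceeds the added weight by at most $2\Delta$.
\end{claim}
\begin{proof}
Map the result into $S$, using $\gamma$ on the old edges and shortest paths for the links. The image is connected, has no edge heavier than $10D$, and is within distance $10D+\rho$ of every vertex. So its weight is at least $\Psi(\rho_{j+4})=w(T)-\Delta\ge w(\Gamma)-2\Delta$.
\end{proof}

Fix one preimage of each vertex of $T$, so that feet can be regarded as vertices of $\Gamma$. An edge $e\in W$ is \emph{straight} if its feet $p,q$ lie on a common strand and $d_\Gamma(p,q)\le4w(e)$. The subpath between them is then the \emph{interval} of $e$. All other edges of $W$ are \emph{winding}.

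\subsection{Phase 2: Straight edges}

\begin{observation}\label{obs:shift}
For any weighted path and any $\lambda>0$, there are two partitions of its vertices into subpaths of length at most $2\lambda$ such that every subpath of length at most $\lambda$ lies in a part of one of them.
\end{observation}
\begin{proof}
Let $t$ be the distance of a vertex from the start of the path. Group the vertices by $\lfloor t/2\lambda\rfloor$ for one partition and by $\lfloor(t+\lambda)/2\lambda\rfloor$ for the other.
\end{proof}

\begin{claim}\label{clm:path}
Let $U$ be a subpath of a strand with ends $a,b$. Let $F$ be the set of straight edges whose intervals lie in $U$. Then $w(F)=O(\Lambda_1)\,(w(U)-d(a,b))$.
\end{claim}
\begin{proof}
Order $U$ from left to right. For $X\subseteq V(U)$, let $\len(X)$ be the sum of the $d$-distances between consecutive elements of $X\cup\{a,b\}$. Adding vertices to $X$ never decreases $\len(X)$. For $s>0$ define
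\[
\Phi(s)=\max_{X\subseteq V(U)}\big(\len(X)-s|X|\big).
\]
This function is non-increasing and takes values in $[d(a,b),w(U)]$. Let $\kappa$ be the least power of two that is at least $\min\{\sigma,1/\eps\}$. We will show that
\begin{equation}\label{eq:level}
|F\cap E_i|=O\left(\frac1{\eps r_i}\right)\big(\Phi(r_i)-\Phi(\kappa r_i)\big).
\end{equation}
This gives $w(F\cap E_i)=O(\eps^{-2})(\Phi(r_i)-\Phi(\kappa r_i))$. Since $r_{i+1}=2r_i$, these differences sum to at most $(w(U)-d(a,b))\log\kappa$, and the claim follows.

Fix $i$ and write $r=r_i$. Apply Observation~\ref{obs:shift} to $U$ with $\lambda=8\ell_i$. Choose the partition whose parts contain the intervals of at least half of $F\cap E_i$, and call its parts \emph{blocks}. Let $m_B$ be the number of these intervals in block $B$. If $m_B>0$, then $\gamma(B)$ is a subtree of $T$ of weight between $r$ and $16\ell_i$. By Observation~\ref{obs:clusters}, the $m_B$ edges form a simple $K_h$-minor-free graph on $O(1/\eps)$ vertices. Hence
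\begin{equation}\label{eq:block}
m_B=O(\min\{\sigma/\eps,1/\eps^2\})=O(\kappa/\eps).
\end{equation}

Next we find a detour inside $B$. Partition $B$ into $O(1/\eps)$ subpaths of length at most $r$. One of them contains the left feet of $t=t_B$ of the edges, where $t\ge1$ and $t=\Omega(\eps m_B)$. Call these edges $e_1,\dots,e_t$, with left feet $p_1,\dots,p_t$ and right feet $q_1,\dots,q_t$. Number them so that the right feet go from left to right. Observation~\ref{obs:feet}(a) gives
\[
d(q_c,q_{c+1})\ge w(e_{c+1})-w(e_c)+98r\qquad(1\le c<t).
\]
Observation~\ref{obs:feet}(b) gives a vertex $z$ between $p_1$ and $q_1$ with $d(p_1,z)+d(z,q_1)\ge w(e_1)+99r$. So the consecutive distances along $Y_B=(p_1,z,q_1,\dots,q_t)$ sum to at least $w(e_t)+98rt$. On the other hand, $d(p_1,q_t)\le w(e_t)+2r$. It follows that inserting $Y_B$ into a set disjoint from $B$ increases $\len$ by at least $96rt_B$: first insert $p_1$ and $q_t$, and then the rest. Also $|Y_B|\le3t_B$.

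Let $X$ attain $\Phi(\kappa r)$. Let $\mathcal B$ be the set of blocks that are disjoint from $X$ and have $m_B>0$. Inserting $Y_B$ into $X$ for all $B\in\mathcal B$ shows that
\[
\Phi(r)\ge\len(X)-r|X|+93r\sum_{B\in\mathcal B}t_B=\Phi(\kappa r)+(\kappa-1)r|X|+93r\sum_{B\in\mathcal B}t_B.
\]
At most $|X|$ blocks meet $X$. Using~\eqref{eq:block} for those blocks, we get
\[
\sum_Bm_B=O(\kappa/\eps)|X|+O(1/\eps)\sum_{B\in\mathcal B}t_B.
\]
Since $\kappa\ge2$, the last two displays imply~\eqref{eq:level}.
\end{proof}

\begin{claim}\label{clm:straight}
The straight edges have total weight $O(\Lambda_1\Delta)$.
\end{claim}
\begin{proof}
Apply Observation~\ref{obs:shift} to every strand with $\lambda=4D$. This gives two families of edge-disjoint subpaths, and every interval lies in a member of one of them. Fix a family, and replace each member $U$ by a link between its ends $a,b$. The graph stays connected, so the quantities $w(U)-d(a,b)$ sum to at most $2\Delta$ by Claim~\ref{clm:surgery}. Now apply Claim~\ref{clm:path} to each member.
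\end{proof}

\subsection{Phase 3: Winding edges}

\begin{claim}\label{clm:winding}
The winding edges are supported by a subforest $Z$ of $T$ with $w(Z)\le136\Delta$.
\end{claim}
\begin{proof}
For each winding edge $e$ and each foot $p$ of $e$, take the \emph{ball} in $\Gamma$ induced by the vertices within $\Gamma$-distance $4w(e)$ of $p$. Let $Z$ be the image under $\gamma$ of the union of all balls. The ball contains at least $w(e)/2$ of the length of the path from $p$ to the other foot. Its image is therefore a subtree of weight at least $w(e)/4$. So $Z$ supports the winding edges, and it remains to bound the weight of the union.

If a ball contains an end of a strand, then each of its edges lies in the first or the last $8D$ of the length of some strand. The union of these balls weighs at most $16D\cdot4\Delta/D=64\Delta$.

Every other ball is a subpath in the interior of one strand. It extends at least $4w(e)-\rho$ to each side of its center. It does not contain the other foot of $e$, since $e$ is winding. Scan these balls by non-increasing radius, and select each ball that is vertex-disjoint from those already selected. Let the selected ball $B_a$ have center $p_a$, edge $e_a$ and other foot $q_a$. Every scanned ball lies on the strand of some $B_a$, within distance $12w(e_a)$ of $p_a$. So the union of the scanned balls weighs at most $24\sum_aw(e_a)$.

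Draw an arc from $a$ to $a'$ if $q_a\in B_{a'}$. This digraph has no loops and has out-degree at most one, so it is $3$-colorable. Choose a color class $I$ that carries at least a third of $\sum_aw(e_a)$. No $q_a$ with $a\in I$ lies in a ball indexed by $I$.

Starting from $\Gamma$, we process the indices $a\in I$ one at a time and maintain a tree. When we reach $a$, the vertex $q_a$ is still present, and $B_a$ is intact and meets no link. So the current $p_a$-to-$q_a$ path begins by running from $p_a$ to an end of $B_a$. Delete this half of $B_a$, keeping its two ends, and add the link $p_aq_a$. The result is again a tree. Its weight has dropped by at least $(4w(e_a)-\rho)-(w(e_a)+2\rho)\ge2w(e_a)$. Claim~\ref{clm:surgery} now gives $\sum_{a\in I}w(e_a)\le\Delta$. Hence the union of the scanned balls weighs at most $72\Delta$.
\end{proof}

\subsection{Phase 4: Edges supported by a forest}

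A \emph{separation} of a graph is a partition $(A,X,B)$ of its vertices with no edge between $A$ and $B$. Its \emph{order} is $|X|$. Put
\[
\beta=(\log h)^{1/100},\qquad k=h\beta^{13},\qquad\text{so that }\ \sigma=h\beta^{50}.
\]
The next lemma says that a well-connected vertex set can have density close to $\sigma$ only if its size is close to $\sigma$.

\begin{lemma}\label{lem:dense}
Let $h$ exceed a suitable absolute constant. Let $J$ be a simple $K_h$-minor-free graph, and let $Y$ be a set of $n\ge1$ of its vertices. Suppose that every separation $(A,X,B)$ of $J$ of order less than $k$ has $\min\{|A\cap Y|,|B\cap Y|\}\le\beta^4k$. Then the number of edges of $J[Y]$ is
\[
O(\sigma n)\left(\frac1\beta+\Big(\frac\sigma n\Big)^{1/16}\right).
\]
\end{lemma}

We will cut the forest into well-connected parts. Our bound on the number of clusters in a part halves from one level to the next, so it is close to $\sigma$ at only a few levels.

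\begin{claim}\label{clm:forest}
If a subforest $Z$ of $T$ supports $F\subseteq W$, then $w(F)=O(\Lambda_2)\,w(Z)$.
\end{claim}
\begin{proof}
Let $n_i=2w(Z)/r_i$. By Observation~\ref{obs:clusters}, each level contributes $O(\sigma n_i\ell_i)=O(\sigma/\eps)w(Z)$. This proves the claim for bounded $h$, so let $h$ be large. It suffices to show that any $1+\lfloor\log\beta\rfloor=\Omega(\log\log h)$ consecutive levels together contribute $O(\sigma/\eps)w(Z)$. Restrict $F$ to such a group of levels. Let $R$ be $\beta$ times the largest $r_i$ in the group, so that $\beta\le R/r_i\le\beta^2$ throughout the group.

\medskip\noindent\emph{Regions.}
Root each component of $Z$. As long as possible, choose a lowest vertex whose subtree weighs more than $R$, put this vertex in a set $X_0$, and remove its subtree from consideration. Then $|X_0|\le w(Z)/R$, and every component of $Z-X_0$ weighs at most $R$. Call these components \emph{regions}. Let $Q$ be the graph on the regions in which two regions are adjacent if an edge of $F$ has a foot in each. For a set $\tau$ of regions, let $w(\tau)$ be their total weight.

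\medskip\noindent\emph{Territories.}
Start with the set of all regions. Suppose that a current set $\tau$ has a separation $(A,X,B)$ of $Q[\tau]$ with $|X|<k$ and $w(A),w(B)\ge\beta kR$. Then replace $\tau$ by $A$ and $B$, and discard $X$. When no such step is possible, call the current sets \emph{territories}. If any step was made, every territory weighs at least $\beta kR$. So there are at most $w(Z)/(\beta kR)$ steps, and the discarded regions weigh at most $w(Z)/\beta$. No edge of $Q$ joins two different territories.

Call an $i$-cluster of $Z$ \emph{lost} if it meets $X_0$ or lies in a discarded region. The number of lost clusters is at most $w(Z)/R+2w(Z)/(\beta r_i)\le2n_i/\beta$. By Observation~\ref{obs:small}, they meet $O(\sigma n_i/\sqrt\beta)$ edges of $\mathcal K_i$. Over the whole group, these edges weigh
\[
O\left(\frac{1+\log\beta}{\sqrt\beta}\cdot\frac\sigma\eps\right)w(Z)=O(\sigma/\eps)\,w(Z).
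\]
Every other $i$-cluster lies in one region. So every other edge of $\mathcal K_i$ joins two clusters of the same territory.

\medskip\noindent\emph{One territory.}
Fix a territory $\tau$ of positive weight and a level $i$. Take the subgraph of $T^+$ formed by the regions of $\tau$ and the edges of $F$ with both feet in these regions. Contract each $i$-cluster that lies in one of these regions, and remove loops and parallel edges. Call the resulting graph $J$, and let $Y$ be the set of contracted clusters.

We check the hypothesis of Lemma~\ref{lem:dense}. Let $(A,X,B)$ be a separation of $J$ of order less than $k$, and let $X'$ be the set of regions meeting $X$. Every other region of $\tau$ is connected in $J-X$, so it lies inside $A$ or inside $B$. This defines a separation $(A',X',B')$ of $Q[\tau]$ of order less than $k$. As $\tau$ is a territory, we may assume $w(A')<\beta kR$. The clusters in $A$ lie in regions of $A'\cup X'$, whose weight is at most $2\beta kR$. So $|A\cap Y|\le4\beta kR/r_i\le4\beta^3k\le\beta^4k$, as required.

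Let $N_i=2w(\tau)/r_i$, so that $|Y|\le N_i$. The bound in Lemma~\ref{lem:dense} increases with $n$, and $J[Y]$ also has at most $N_i^2$ edges. Since $\mathcal K_i$ is simple and $\ell_iN_i=200w(\tau)/\eps$, the edges of $\mathcal K_i$ inside $\tau$ weigh
\[
O(\sigma/\eps)\,w(\tau)\left(\frac1\beta+\min\left\{\frac{N_i}\sigma,\Big(\frac\sigma{N_i}\Big)^{1/16}\right\}\right).
\]
As $N_{i+1}=N_i/2$, the minima are bounded by two geometric series and sum to $O(1)$. The terms $1/\beta$ also sum to $O(1)$ over the group. Summing over the territories completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:window}]
If $T^\circ$ has an edge, the straight edges weigh $O(\Lambda_1\Delta)$ by Claim~\ref{clm:straight}. The winding edges weigh $O(\Lambda_2\Delta)$ by Claims~\ref{clm:winding} and~\ref{clm:forest}.

If $T^\circ$ is a single vertex, then $w(T)\le\Delta$ by~\eqref{eq:core}. Moreover $T$ supports $W$, because $w(T)\ge w(e)-2\rho$ for every $e\in W$. So Claim~\ref{clm:forest} gives $w(W)=O(\Lambda_2\Delta)$.
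\end{proof}

\section{Bounding the density of a well-connected set}\label{sec:dense}

In this section we prove Lemma~\ref{lem:dense}. Norin and Postle~\cite{NP23} showed that a sufficiently connected $K_h$-minor-free graph has at most $h\polylog h$ vertices. We follow their plan, with the linking strategy of~\cite{Thomason01,NPS23}. We need a weaker connectivity hypothesis, and a size bound that loses only a constant factor when the density is $\Omega(\sigma)$. The facts (M1)--(M5) and the constant $c_0$ are in Appendix~\ref{app:notation}.

We may assume that $J[Y]$ has an edge. Write its density as $c_0\sigma/s$; then $s>1$ by (M1). If $s>\beta$ we are done, so let $s\le\beta$. It suffices to show that $n=O(\sigma s^{16})$.

\begin{claim}\label{clm:pieces}
$J[Y]$ contains $\Omega(n/(\sigma s^4))$ vertex-disjoint $\mu$-connected subgraphs with $O(\sigma s^2)$ vertices each, where $\mu=\Theta(\sigma/s^2)$.
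\end{claim}
\begin{proof}
Note that $h\le\sigma/(s\beta^{49})$. By Observation~\ref{obs:small}, there is an absolute constant $c>0$ such that deleting at most $cn/s^2$ vertices from $J[Y]$ leaves at least half of its edges. The remaining graph has density at least $c_0\sigma/(2s)$, and by (M1) it has no minor of density $c_0\sigma$ or more. By (M3), it has a subgraph with $O(\sigma s^2)$ vertices and density $\Omega(\sigma/s^2)$. By (M4), that subgraph contains an $\Omega(\sigma/s^2)$-connected subgraph. Extract such subgraphs until more than $cn/s^2$ vertices have been used.
\end{proof}

Since $\mu=\Omega(h\beta^{48})$ and $h$ is large, $\mu$ exceeds any fixed multiple of $\beta^4k=h\beta^{17}$.

\begin{claim}\label{clm:smallclique}
There is an integer $t=\Theta(h/s^6)$, with $1\le t\le h/3$, such that the following holds. If $H$ is one of the subgraphs of Claim~\ref{clm:pieces} and $|P|\le2k$, then some set $P'\subseteq V(H)\setminus P$ of at most $\mu/4$ vertices induces a graph with a $K_{2t}$ minor.
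\end{claim}
\begin{proof}
The graph $H-P$ has minimum degree at least $\mu/2$. A uniformly random set of $\lfloor\mu/4\rfloor$ of its vertices induces a graph of expected density $\Omega(\mu^2/|V(H)|)=\Omega(\sigma/s^6)$. Apply (M1) with $t=\lfloor c'h/s^6\rfloor$ for a small absolute constant $c'>0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:dense}]
Partition the labels $1,\dots,h$ into $q=\lceil h/t\rceil\ge3$ groups of size at most $t$. Let $m=\binom q2=O(s^{12})$. For large $h$ we have $hm<k$. We show that Claim~\ref{clm:pieces} gives fewer than $m$ subgraphs, which implies $n=O(\sigma s^{16})$.

Suppose instead that we have subgraphs $H_1,\dots,H_m$, and assign one to each pair of groups. Let $J^+$ be obtained from $J$ by making each $V(H_c)$ a clique. In each $H_c$ with $c\ge2$, choose $h$ terminals and label them $1,\dots,h$.

There are $h(m-1)$ vertex-disjoint paths in $J^+$ from the terminals to $V(H_1)$. Otherwise, Menger's theorem gives a set $X$ of fewer than $h(m-1)$ vertices that separates the terminals from $V(H_1)$. Some terminal, say in $H_c$, lies outside $X$. Then the cliques $V(H_c)\setminus X$ and $V(H_1)\setminus X$ are in different components of $J^+-X$. Each has more than $\mu-k>\beta^4k$ vertices of $Y$, contrary to the hypothesis.

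Shorten these paths to induced paths of $J^+$ with the same ends. Each then meets each $H_c$ in at most two vertices. Let $B_a$ be the set of vertices on the paths whose terminal has label $a$. The sets $B_1,\dots,B_h$ are disjoint, each is connected in $J^+$, and each meets every $H_c$. The set $P_c=V(H_c)\cap\bigcup_aB_a$ has at most $2k$ vertices.

We now enlarge the sets $B_a$ inside each $H_c$ separately. Take the set $P'_c$ given by Claim~\ref{clm:smallclique} for $P_c$. It contains pairwise adjacent branch sets $C_a$, one for each label $a$ in the two groups assigned to $H_c$. Choose distinct vertices $z_a\in V(H_c)\setminus(P_c\cup P'_c)$ such that $z_a$ is adjacent to $C_a$. This is possible because the minimum degree of $H_c$ exceeds $\mu/4+2k+h$. The graph $H_c-P'_c$ is $3\mu/4$-connected. By (M5), it has disjoint connected subgraphs, one for each of the $h$ labels, such that the subgraph for $a$ contains $B_a\cap V(H_c)$, and also $z_a$ if that is defined. Add this subgraph to $B_a$, together with $C_a$ if that is defined.

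The enlarged sets are still disjoint. They are connected in $J$, since the ends of any edge of $J^+[B_a]$ that is missing from $J$ are now joined inside $B_a\cap V(H_c)$ for some $c$. Any two labels lie in a common pair of groups, so the sets are pairwise adjacent. This is a $K_h$ minor of $J$, a contradiction.
\end{proof}

\section{Matching the upper bound}\label{sec:lower}

An edge $e$ is \emph{forced} if every other path between its ends is longer than $(1+\eps)w(e)$. Forced edges belong to every $(1+\eps)$-spanner.

With unit weights, every edge is forced. There are connected $K_h$-minor-free graphs of density $\Omega(\sigma)$~\cite{FdlV83,Kostochka84}, and they prove the lower bound of Theorem~\ref{thm:main} for $\eps>1/32$. So let $\eps\le1/32$. An edge stays forced when $\eps$ decreases, so we may round $\eps$ up to a power of two. We prove the bounds $\Omega(\Lambda_1)$ and $\Omega(\Lambda_2)$ separately.

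Both constructions add \emph{chords} to a weighted tree $T$. Fix a function $f$ on $V(T)$ with $|f(x)-f(y)|\le d_T(x,y)$, and numbers $0<\delta<1$ and $\alpha>0$. The \emph{span} of a chord $xy$ is $|f(x)-f(y)|$. A chord of span $s$ gets weight
\begin{equation}\label{eq:chord}
(1-\delta)s+\alpha.
\end{equation}
For chords $e=xy$ and $e'=x'y'$, let $\lambda(e,e')$ be the minimum of $d_T(x,x')+d_T(y,y')$ over the two ways of naming the ends of $e'$. It is at least the difference of their spans.

\begin{claim}\label{clm:forced}
A chord $e=xy$ is forced if the following conditions hold.
\begin{enumerate}[(a)]
\item $d_T(x,y)>(1+\eps)w(e)$.
\item $\alpha>\eps w(e)$.
\item For every other chord $e'$, either $\delta\lambda(e,e')>\eps w(e)$, or $w(e')=w(e)$ and $\lambda(e,e')>\eps w(e)$.
\end{enumerate}
\end{claim}
\begin{proof}
Consider an $x$-to-$y$ path that avoids $e$, uses $c$ chords, and has length $\lambda$ in $T$. Its length is at least
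\[
(1-\delta)|f(x)-f(y)|+c\alpha+\delta\lambda=w(e)+(c-1)\alpha+\delta\lambda.
\]
Condition (a) handles $c=0$, and (b) handles $c\ge2$. If the path has a single chord $e'$, then $\lambda\ge\lambda(e,e')$ and the length equals $w(e')+\lambda$. So either alternative in (c) suffices.
\end{proof}

\subsection{The first term: Chords of a path}

Let $\delta\le1/2$ be a power of two. A \emph{$\delta$-gadget} is a path of length $L$ together with chords, with the following properties.
\begin{description}
\item[G1] Every chord is forced, and every path edge is a shortest path between its ends.
\item[G2] The distance between the two ends of the path is at least $(1-\delta)L$. It also exceeds $(1+\eps)w(e)$ for every edge $e$.
\item[G3] The graph is $K_h$-minor-free even after the two ends of the path are joined by an edge.
\end{description}
The recursion in the next claim follows Le and Solomon~\cite{LS23}.

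\begin{claim}\label{clm:recursion}
If the chords of some $\delta$-gadget weigh at least $AL$, then there is a $K_h$-minor-free graph all of whose $(1+\eps)$-spanners have lightness at least $A/(4\delta)$.
\end{claim}
\begin{proof}
Start with one path edge of weight $1$. In each round, replace every path edge $xy$ by a copy of the gadget, scaled so that the distance between its ends is $w(xy)$. Distances between old vertices do not change, even after the removal of an old chord. So old chords stay forced. A path that joins two vertices of a copy but leaves the copy contains an $x$-to-$y$ subpath, which by induction has length at least $w(xy)$. By G2, property G1 therefore holds for the whole graph after every round. By G3, the graph is a subgraph of a clique-sum of $K_h$-minor-free graphs.

The path edges form a spanning path. In each round its weight is multiplied by a factor between $1$ and $1/(1-\delta)$. After $1/\delta$ rounds it weighs at most $(1-\delta)^{-1/\delta}\le4$. Every round adds chords of weight at least $A$.
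\end{proof}

Suppose first that $h\ge64$. Let $\kappa\ge2$ be the largest power of two that is at most $\min\{\sqrt h/4,1/(8\eps)\}$, and put
\[
L=4\kappa^2,\qquad\delta=4\kappa\eps,\qquad\alpha=\delta\kappa.
\]
Let $T$ be the path on $\eps\mathbb Z\cap[0,L]$ with edges of weight $\eps$, and let $f(x)=x$. The spans will be the $\kappa\log\kappa$ integers
\[
s=2^ia,\qquad 1\le i\le\log\kappa,\quad\kappa\le a<2\kappa.
\]
They lie in $[2\kappa,L/2)$, and every span other than $s$ differs from $s$ by at least $s/(2\kappa)$. For each span $s$ and each multiple $x$ of $\eps s$ in $[0,L/2]$, add a chord from $x$ to $x+s$ with weight~\eqref{eq:chord}.

\begin{claim}\label{clm:gadget}
This graph is a $\delta$-gadget whose chords weigh at least $L\kappa\log\kappa/(4\eps)$.
\end{claim}
\begin{proof}
A chord $e$ of span $s$ has $s/2\le w(e)\le(1-\delta/2)s$. Hence $(1+\eps)w(e)<s$ and $\eps w(e)<\eps L=\alpha$. Another chord $e'$ of the same span has $\lambda(e,e')\ge2\eps s$. A chord $e'$ of a different span has $\delta\lambda(e,e')\ge\delta s/(2\kappa)=2\eps s$. So $e$ is forced by Claim~\ref{clm:forced}. Path edges are the lightest edges, and G1 follows. Every edge $xy$ weighs at least $(1-\delta)|x-y|$, so the ends of the path are at distance at least $(1-\delta)L\ge L/2$. This gives G2.

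For G3, group the vertices by their residue modulo $1$. Chords, and the edge from $0$ to $L$, stay inside a class. Path edges join cyclically consecutive classes. We get a path decomposition by taking, as bags, the class of $0$ together with two consecutive classes. The bags have at most $3L+1<h$ vertices, so there is no $K_h$ minor.

Finally, there are at least $L/(2\eps s)$ chords of span $s$, and together they weigh at least $L/(4\eps)$.
\end{proof}

Claims~\ref{clm:recursion} and~\ref{clm:gadget} give lightness at least $(\log\kappa)/(64\eps^2)=\Omega(\Lambda_1)$.

For $6\le h<64$ we only need the bound $\Omega(1/\eps^2)$ of~\cite{LS23}, which can be recovered as follows. Take the path on $\eps\mathbb Z\cap[0,2]$, and join each $x<1$ to $x+1$ by a chord of weight $1-2\eps$. A path avoiding a chord $e$ and joining its ends has length at least $1$, $w(e)+2\eps$ or $2w(e)$, according as it uses zero, one or more chords. So all chords are forced. Joining $0$ to $2$ gives a subdivided M\"obius ladder. This can be drawn with one crossing, so it has no $K_6$ minor. We have a $2\eps$-gadget with $A=1/(4\eps)$.

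\subsection{The second term: Chords of a comb}

Let $C$ be a large absolute constant. Suppose that $\eps\sigma<C$. Then $\sigma\log(2/\eps)$ is at most $C\eps^{-1}\log(2/\eps)$. It is also at most $\sigma\log\sigma+2/\eps=O(\eps^{-1}\log h)$. So $\Lambda_2=O(\Lambda_1)$, and there is nothing more to prove. From now on $\eps\sigma\ge C$; in particular, $h$ is large.

The next claim adapts the calculation of Bollob\'as, Catlin and Erd\H{o}s~\cite{BCE80} for minors of random graphs.

\begin{claim}\label{clm:random}
Let $A$ be a graph with $n\le\sigma/8$ vertices and at most $n^2/(2\log h)$ edges. Let $V_1,V_2$ be disjoint sets of $n/4$ vertices each. There is a set of at least $n^2/64$ edges between $V_1$ and $V_2$ whose union with $A$ has no $K_{\lceil h/2\rceil}$ minor.
\end{claim}
\begin{proof}
Take each pair in $V_1\times V_2$ independently with probability $1/2$. With probability at least $1/2$ we take enough pairs.

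A $K_{\lceil h/2\rceil}$ minor has $\lceil h/4\rceil$ branch sets of size at most $4n/h\le\frac12\sqrt{\log h}$. There are at most $(h+1)^n$ choices of such disjoint sets; fix one. The graph $A$ has at most $h^2/128$ edges, so for large $h$ at least $h^2/64$ pairs of these sets are not adjacent in $A$. Each such pair stays non-adjacent with probability at least $2^{-(\log h)/4}=h^{-1/4}$, independently of the other pairs. So the minor exists with probability at most $(h+1)^n\exp(-h^{7/4}/64)<1/2$.
\end{proof}

Let $b\ge8$ be a power of two with $\log h\le b<2\log h$. Put $L_i=8b^i$ and $g_i=4\eps L_i$, and let $m\ge0$ be the largest integer with $g_m\le1$. Then
\begin{equation}\label{eq:m}
m+1=\Omega\left(1+\frac{\log(1/\eps)}{\log\log h}\right).
\end{equation}
The tree $T$ has a \emph{spine}, which is a path on $0,1,\dots,L_m-1$ with unit edges. At each spine vertex we attach $p=\lfloor\eps\sigma/2\rfloor$ \emph{teeth}. A tooth is a path of length $1$ made of edges of weight $g_0$. Let $f$ map each vertex to its nearest spine vertex, and let $\delta=1/2$ and $\alpha=1$.

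For $0\le i\le m$, an \emph{$i$-portal} is a tooth vertex whose distance from the spine is a positive multiple of $g_i$. Divide the spine into runs of $L_i$ consecutive vertices. A run together with its teeth is an \emph{$i$-block}. Every $i$-block has the same number
\[
n=\frac{pL_i}{g_i}=\frac p{4\eps}\in[\sigma/16,\sigma/8]
\]
of $i$-portals.

For each $i$-block, define an auxiliary graph $A$ on its $i$-portals. If $i=0$, it consists of the edges of $T$ between them. If $i\ge1$, it joins every two of them that lie in the same $(i-1)$-block. It has at most $\max\{n,n^2/(2b)\}\le n^2/(2\log h)$ edges. Let $V_1$ and $V_2$ be the $i$-portals over the first and the last quarter of the run. The edges given by Claim~\ref{clm:random} become the \emph{$i$-chords} of the block, with weights~\eqref{eq:chord}. Let $G$ consist of $T$ and all chords.

\begin{claim}\label{clm:combweight}
Every $(1+\eps)$-spanner of $G$ has lightness $\Omega(\Lambda_2)$.
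\end{claim}
\begin{proof}
An $i$-chord $e$ has span $s$ with $L_i/2<s<L_i$. In particular $s\ge5$, so $L_i/4\le w(e)=s/2+1\le0.7s$. Thus $\eps w(e)<g_i/4<1$, and conditions (a) and (b) of Claim~\ref{clm:forced} hold. Distinct $i$-portals are at tree distance at least $g_i$. The span of an $i'$-chord with $i'\ne i$ differs from $s$ by at least $L_i/4\ge g_i$. So $\lambda(e,e')\ge g_i$ for every other chord $e'$, and (c) holds. All chords are therefore forced.

For each $i$, the $i$-chords weigh at least $(L_m/L_i)(n^2/64)(L_i/4)=L_mn^2/256$. Also $w(T)\le2pL_m=8\eps nL_m$. The lightness is thus $\Omega((m+1)n/\eps)$, and~\eqref{eq:m} finishes the proof.
\end{proof}

\begin{claim}\label{clm:combminor}
$G$ is $K_h$-minor-free.
\end{claim}
\begin{proof}
The blocks form a tree under inclusion. The bag of a $0$-block consists of all its vertices. For $i\ge1$, the bag of an $i$-block consists of its $i$-portals and the first and last spine vertices of each of its $b$ children. Every $(i+1)$-portal is an $i$-portal, so these bags form a tree decomposition of $G$. For $i<m$, the bag of an $i$-block meets the bag of its parent in two spine vertices and in the $(i+1)$-portals of the block, of which there are $n/b$.

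Consider the torso of the bag of an $i$-block. Delete its spine vertices and, if $i<m$, its $(i+1)$-portals. This removes at most $2b+n/b\le h/2$ vertices. Every remaining edge is an $i$-chord of this block or an edge of its auxiliary graph $A$. By Claim~\ref{clm:random}, what remains has no $K_{\lceil h/2\rceil}$ minor. So no torso has a $K_h$ minor, and neither does $G$.
\end{proof}

This completes the proof of Theorem~\ref{thm:main}.

\section{Excluding $K_5$}\label{sec:five}

For the lower bound of Theorem~\ref{thm:five}, take a path on $\lceil1/\eps\rceil$ vertices with edges of weight $2\eps$. Join a new vertex to all of them by edges of weight $1$. The graph is outerplanar, the edges at the new vertex are forced, and there is a spanning tree of weight at most $3$.

For the upper bound, let $S$ be the greedy spanner and let $M\subseteq S$ be a minimum spanning tree. We do not subdivide edges or change $\eps$; property~\eqref{eq:greedy} holds as it stands. We describe the charging scheme as a game. A \emph{token} is an unordered pair of vertices, not necessarily distinct or adjacent. A \emph{move} replaces two tokens $xy$ and $yz$ by one token $xz$. A sequence of moves \emph{visits} an edge if that edge is a token at some time.

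\begin{claim}\label{clm:tokens}
Start with $c$ tokens on each edge of $M$. If some sequence of moves visits every edge of $S$, then $w(S)\le(1+c/\eps)w(M)$.
\end{claim}
\begin{proof}
Let each token carry a walk in $S$ between its ends. Initially this is its edge, and a move concatenates two walks. When an edge $e\in E(S)\setminus E(M)$ is visited for the first time, replace the walk of that token by $e$. No walk contained $e$ before, so by~\eqref{eq:greedy} the total length of the walks drops by at least $\eps w(e)$. This total starts at $c\,w(M)$ and is never negative.
\end{proof}

\begin{claim}\label{clm:planar}
Let $A$ be a subtree of a plane graph.
\begin{enumerate}[(a)]
\item With two tokens on each edge of $A$, we can visit all edges with both ends in $A$.
\item Let $B$ be a subtree disjoint from $A$. With one token $ab$, where $a\in A$ and $b\in B$, and four tokens on each edge of $A\cup B$, we can visit all $A$-to-$B$ edges and finish with a token $ab$.
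\end{enumerate}
\end{claim}
\begin{proof}
Part (a) is the argument of~\cite{ADDJS93}. The walk around $A$ uses each edge of $A$ twice. By planarity, the other edges with both ends in $A$ cut off a laminar family of subwalks. Merge the tokens of each subwalk, from the innermost outwards.

For (b), a move can slide one end of the token $ab$ along a tree edge. The $A$-to-$B$ edges have the same cyclic order clockwise around $A$ as counterclockwise around $B$. Slide the two ends around their trees so as to visit these edges in order, and then return to $a$ and $b$. Each end makes at most two full trips.
\end{proof}

We may assume that $S$ has at least four vertices, since otherwise part (a) suffices. Extend $S$ to an edge-maximal $K_5$-minor-free graph $G$ on the same vertex set; the new edges need no weights. By Wagner's theorem (M6), $G$ is a union of induced subgraphs $P_0,\dots,P_m$, called \emph{pieces}. Each piece is a plane triangulation or a Wagner graph. For $i\ge1$, the piece $P_i$ meets the union of the earlier pieces in a clique $R_i$ of size two or three. By splitting along separating triangles, we may assume that every triangle of a planar piece bounds a face. Let $R_0$ consist of one vertex of $P_0$.

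The \emph{parent} of $i\ge1$ is the earliest piece containing $R_i$. Thus pieces with the same set $R_i$ are siblings, and never parent and child. Let $V_i$ be the set of vertices that first appear in $i$ or in a descendant of $i$. All neighbors of $V_i$ outside $V_i$ lie in $R_i$.

Call $i$ \emph{active} if $M$ contains a \emph{witness}: a path between two vertices of $R_i$ whose interior is nonempty and lies in $V_i$. Piece $0$ is inactive. Recursively, let $G_i$ be the union of $P_i$ and the graphs $G_c$ of the active children $c$ of $i$. Let $F_i$ be the spanning forest of $G_i$ formed by the edges of $M$ in $G_i$ that do not lie inside $R_i$.

If $c$ is inactive, a path of $M$ with both ends outside $V_c$ cannot enter $V_c$. Hence every component of $F_i$ meets $R_i$, and every witness for $i$ lies in $F_i$. If $i$ is inactive, each component of $F_i$ contains exactly one vertex of $R_i$. As $i$ ranges over the inactive pieces, the graphs $G_i$ cover $G$ and the forests $F_i$ are edge-disjoint.

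\begin{claim}\label{clm:four}
For every inactive $j$, the graph $G_j$ is the union of four planar subgraphs, each containing $F_j$.
\end{claim}
\begin{proof}
We consider only the pieces that make up $G_j$. Call two active pieces $i,i'$ \emph{twins} if $R_i=R_{i'}$ is a triangle. No third active piece has the same triangle, since three witnesses would contain a cycle of $M$. For the same reason, $F_i$ has exactly two components, and $F_i\cup F_{i'}$ is connected.

An edge of $G_i$ is \emph{crossing} for the twin $i$ if it joins the two components of $F_i$ and does not lie inside $R_i$. Such an edge is not in $M$. It is not crossing for any proper ancestor $a$ of $i$, because $F_a$ contains $F_i\cup F_{i'}$. So every edge is crossing for at most one twin. From each pair of twins, put the crossing edges of one into a set $D_1$ and those of the other into a set $D_2$. These two sets are disjoint.

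Now let $P_i$ be a Wagner graph, and recall that it has no triangle. Consider its edges that lie in $M$ or equal $R_c$ for an active child $c$. They form a forest, since otherwise witnesses would give a cycle of $M$. So at least $12-7-1=4$ edges of $P_i$ are neither of this kind nor equal to $R_i$. They belong to no other piece of $G_j$. Put two of them into a set $D'_1$ and two others into a set $D'_2$. Deleting two edges from the Wagner graph leaves a connected graph with cycle space of dimension three, and such a graph is planar.

The four graphs $G_j-D_a-D'_b$, for $a,b\in\{1,2\}$, contain $F_j$ and cover $G_j$. Fix $a$ and $b$. Let $G_i^*$ be obtained from $G_i$ by making the deletions due to Wagner pieces in $G_i$ and to twins strictly below $i$. It contains the clique $R_i$. We show, from the leaves upwards, that $G_i^*$ has a plane drawing in which $R_i$ bounds a face if it is a triangle.

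Draw $P_i$, without its two deleted edges if it is a Wagner graph. First take the active children $c$ for which $R_c$ is a triangle, leaving out the twins assigned to $D_a$. Their triangles differ from each other and from $R_i$, so we can draw each $G_c^*$ in the face bounded by $R_c$. For a twin assigned to $D_a$, deleting its crossing edges leaves two planar parts, one attached along an edge and the other at a vertex. Every remaining active child is attached along an edge. Each of these parts can be drawn next to its edge or vertex, in a face other than the one reserved for $R_i$. Since $G_j^*=G_j-D_a-D'_b$, the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:five}]
We build a sequence of moves that visits every edge of $G$, treating the inactive pieces $j$ in increasing order. When we reach $j$, the sequence already visits the edges inside $R_j$, since they belong to the parent of $j$.

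Consider each of the four planar graphs of Claim~\ref{clm:four}. Apply Claim~\ref{clm:planar}(a) to each component of $F_j$. For each pair of components, let $a,b$ be their vertices in $R_j$, and insert the moves of Claim~\ref{clm:planar}(b) at a time when $ab$ is a token. That token is returned, so all later moves remain valid.

The forest $F_j$ has at most three components, so we have used at most $4(2+2\cdot4)=40$ fresh tokens on each of its edges. The forests are edge-disjoint, and Claim~\ref{clm:tokens} applies with $c=40$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ADDJS93} I.~Alth\"ofer, G.~Das, D.~Dobkin, D.~Joseph, and J.~Soares. On sparse spanners of weighted graphs. \emph{Discrete Comput. Geom.}, 9:81--100, 1993.

\bibitem{BHT25} G.~Bodwin, G.~Hoppenworth, and Z.~Tan. Multiplicative spanners in minor-free graphs. arXiv:2504.16463, 2025.

\bibitem{BCE80} B.~Bollob\'as, P.~A. Catlin, and P.~Erd\H{o}s. Hadwiger's conjecture is true for almost every graph. \emph{European J. Combin.}, 1:195--199, 1980.

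\bibitem{BT96} B.~Bollob\'as and A.~Thomason. Highly linked graphs. \emph{Combinatorica}, 16:313--320, 1996.

\bibitem{BLW17} G.~Borradaile, H.~Le, and C.~Wulff-Nilsen. Minor-free graphs have light spanners. In \emph{Proc. FOCS}, pages 767--778, 2017. arXiv:1711.00821.

\bibitem{CW16} S.~Chechik and C.~Wulff-Nilsen. Near-optimal light spanners. In \emph{Proc. SODA}, 2016.

\bibitem{DHK11} E.~D. Demaine, M.~Hajiaghayi, and K.~Kawarabayashi. Contraction decomposition in $H$-minor-free graphs and algorithmic applications. In \emph{Proc. STOC}, 2011.

\bibitem{ENS15} M.~Elkin, O.~Neiman, and S.~Solomon. Light spanners. \emph{SIAM J. Discrete Math.}, 29:1312--1321, 2015.

\bibitem{FdlV83} W.~Fernandez de la Vega. On the maximum density of graphs which have no subcontraction to $K^s$. \emph{Discrete Math.}, 46:109--110, 1983.

\bibitem{Grigni00} M.~Grigni. Approximate TSP in graphs with forbidden minors. In \emph{Proc. ICALP}, 2000.

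\bibitem{GH12} M.~Grigni and H.-H. Hung. Light spanners in bounded pathwidth graphs. In \emph{Proc. MFCS}, 2012.

\bibitem{GS02} M.~Grigni and P.~Sissokho. Light spanners and approximate TSP in weighted graphs with forbidden minors. In \emph{Proc. SODA}, 2002.

\bibitem{Kostochka84} A.~V. Kostochka. Lower bound of the Hadwiger number of graphs by their average degree. \emph{Combinatorica}, 4:307--316, 1984.

\bibitem{LS23} H.~Le and S.~Solomon. A unified framework for light spanners. In \emph{Proc. STOC}, 2023. arXiv:2008.10582; see also arXiv:2111.13748.

\bibitem{Loch12} R.~M. {\L}ochowski. On the generalisation of the Hahn--Jordan decomposition for real c\`adl\`ag functions. arXiv:1210.3932, 2012.

\bibitem{Mader72} W.~Mader. Existenz $n$-fach zusammenh\"angender Teilgraphen in Graphen gen\"ugend grosser Kantendichte. \emph{Abh. Math. Sem. Univ. Hamburg}, 37:86--97, 1972.

\bibitem{NP23} S.~Norin and L.~Postle. Connectivity and choosability of graphs with no $K_t$ minor. \emph{J. Combin. Theory Ser. B}, 158, 2023. arXiv:2004.10367.

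\bibitem{NPS23} S.~Norin, L.~Postle, and Z.-X. Song. Breaking the degeneracy barrier for coloring graphs with no $K_t$ minor. \emph{Adv. Math.}, 422, 2023. arXiv:1910.09378.

\bibitem{PS89} D.~Peleg and A.~A. Sch\"affer. Graph spanners. \emph{J. Graph Theory}, 13:99--116, 1989.

\bibitem{Thomason84} A.~Thomason. An extremal function for contractions of graphs. \emph{Math. Proc. Cambridge Philos. Soc.}, 95:261--265, 1984.

\bibitem{Thomason01} A.~Thomason. The extremal function for complete minors. \emph{J. Combin. Theory Ser. B}, 81:318--338, 2001.

\bibitem{Wagner37} K.~Wagner. \"Uber eine Eigenschaft der ebenen Komplexe. \emph{Math. Ann.}, 114:570--590, 1937.

\end{thebibliography}

\appendix

\section{Notation and definitions}\label{app:notation}

Input graphs are finite, simple and connected, with positive edge weights. We write $w(\cdot)$ for the total edge weight of a subgraph or an edge set, and $d_G$ for distance in $G$. The \emph{density} of a simple graph is its number of edges divided by its number of vertices. A $K_h$ minor is given by $h$ disjoint, connected, pairwise adjacent vertex sets, called \emph{branch sets}.

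In a tree decomposition, the \emph{torso} of a bag is the subgraph that it induces, with its intersection with each neighboring bag made into a clique. If no torso has a $K_h$ minor, then the graph has none. Equivalently, clique-sums preserve $K_h$-minor-freeness.

We use the following results on simple graphs. The constants $c_0,\dots,c_3$ are absolute, and theorem numbers refer to the arXiv versions.

\begin{description}
\item[(M1)] (Kostochka~\cite{Kostochka84}, Thomason~\cite{Thomason84}.) For $t\ge2$, every graph of density at least $c_0t\sqrt{\log t}$ has a $K_t$ minor.

\item[(M2)] (Norin and Postle~\cite[Theorem~3.2]{NP23}.) For $t\ge3$, a $K_t$-minor-free bipartite graph with sides $A,B$ has at most $c_1t\sqrt{\log t}\sqrt{|A||B|}+(t-2)(|A|+|B|)$ edges.

\item[(M3)] (Norin, Postle and Song~\cite[Theorem~2.4]{NPS23}, with $\delta=1$.) Suppose that a graph has density $a\ge c_2$ and has no minor of density $b$ or more. Then it has a subgraph with at most $c_2b^3/a^2$ vertices and density at least $a^2/(c_2b)$.

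\item[(M4)] (Mader~\cite{Mader72}.) A graph of density $a$ has a subgraph of connectivity at least $a/2$.

\item[(M5)] (Bollob\'as and Thomason~\cite{BT96}; see~\cite[Theorem~3.4]{NPS23}.) In a $c_3p$-connected graph, let $X_1,\dots,X_q$ be disjoint nonempty vertex sets of total size at most $p$. Then there are vertex-disjoint connected subgraphs containing $X_1,\dots,X_q$ respectively.

\item[(M6)] (Wagner~\cite{Wagner37}.) Every edge-maximal $K_5$-minor-free graph with at least four vertices can be built from plane triangulations and copies of the Wagner graph by pasting along triangles and edges. The \emph{Wagner graph} is the $8$-cycle with its four long diagonals.
\end{description}

\begin{observation}\label{obs:small}
Let $0<\eta\le1$. In a simple $K_h$-minor-free graph with at most $n$ vertices, any set $X$ of at most $\eta n$ vertices meets $O(\sigma\sqrt\eta+h)\,n$ edges.
\end{observation}
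\begin{proof}
Apply (M1) to the edges inside $X$, and (M2) to the edges leaving $X$.
\end{proof}

\section{Greedy spanners and the reduction to short tree edges}\label{app:greedy}

The greedy algorithm~\cite{ADDJS93} scans the edges from lightest to heaviest. It keeps an edge $xy$ exactly when the edges kept so far contain no $x$-to-$y$ path of length at most $(1+\eps)w(xy)$. The output $S$ is a $(1+\eps)$-spanner, and it contains a minimum spanning tree $M$ of the input.

On any cycle $C$ of $S$, the edge kept last is a heaviest edge. Therefore
\begin{equation}\label{eq:girth}
w(C)>(2+\eps)w(e)\qquad\text{for every cycle $C$ of $S$ and every $e\in C$.}
\end{equation}
This is the weighted girth condition of Elkin, Neiman and Solomon~\cite{ENS15}, and it implies~\eqref{eq:greedy}. It is preserved when we decrease $\eps$, scale all weights, or subdivide an edge into parts of the same total weight.

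For Section~\ref{sec:bound}, first replace $\eps$ by the power of two in $(2^{-11}\eps,2^{-10}\eps]$. This changes $\Lambda_1$ and $\Lambda_2$ by constant factors. Next scale the weights so that all edges weigh at least $1$. Finally, subdivide the edges of $M$ into parts of weight at most $\eps^2$. Subdividing creates no $K_h$ minor and does not change $w(S)/w(M)$. Our bounds do not depend on the number of vertices, so no rounding of weights is needed.

\end{document}
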